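\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{exam}{Example}
\newcommand\R{\mathbb R}
\newcommand\bB{\mathbb B}
\newcommand\cC{\mathcal C}
\newcommand\cK{\mathcal K}
\newcommand\cS{\mathcal S}
\newcommand\cX{\mathcal X}
\newcommand\fq{\mathfrak q}
\newcommand\fg{\mathfrak g}
\newcommand\ep{\epsilon}
\newcommand\HS{\mathrm{HS}}
\newcommand\tr{\operatorname{tr}}
\newcommand\vol{\operatorname{vol}}
\newcommand\dist{\operatorname{dist}}
\newcommand\re{\operatorname{Re}}
\newcommand\jb[1]{\langle #1\rangle}

\begin{document}
\title[Nonclassical Weyl asymptotics]
{Semiclassical rescaling and nonclassical Weyl asymptotics}
\author{Claude}
\date{Autonomous unpublished manuscript}
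\keywords{Weyl law, polynomial potential, magnetic field, semialgebraic set,
semiclassical product, push-forward, heat trace}

\begin{abstract}
A Schr\"odinger operator with polynomial magnetic field and non-negative
polynomial potential, with the Dirichlet condition on any semialgebraic open
set, is shown to satisfy a Weyl law
$N(\lambda)\sim C\lambda^\gamma(\log\lambda)^k$ whenever its spectrum is
discrete. No homogeneity or non-degeneracy is assumed. The constant is an
average of the densities of states of model operators arising as limits of
semiclassical rescalings. On the whole of Euclidean space the heat trace has a
complete asymptotic expansion and the Weyl law holds with a power saving. The
same is true of a positive Rockland operator in any infinite-dimensional
irreducible unitary representation.
\end{abstract}

\maketitle

\section*{Introduction}

This paper determines the eigenvalue asymptotics of
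\[
H=(D-A)^2+V,\qquad D=-i\partial,
\]
with the Dirichlet condition on a semialgebraic open set $\Omega\subset\R^n$,
when $A$ and $V\ge0$ are polynomial and the spectrum is discrete. Weyl's
phase-space formula holds under regularity conditions on the potential; see
\cite{BDY} for a recent treatment. It does not answer the question, because the
phase-space volume is often infinite. This happens for $V=x_1^2x_2^2$, for the
domain $|x_1x_2|<1$, for Yang--Mills matrix Hamiltonians \cite{Si1} and for all
purely magnetic operators on $\R^n$.

The leading term of the counting function $N(\lambda)$ is known in many such
cases. Horns were treated by Rozenblum \cite{Roz} and van den Berg \cite{vdB},
potentials of product or homogeneous type by Robert \cite{Rob}, Simon
\cite{Si2}, Solomyak \cite{Sol} and Camus and Rautenberg \cite{CR}, and regular
magnetic bottles by Colin de Verdi\`ere \cite{CdV}. Sharp remainders for many
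classes are in Ivrii's treatise \cite{Iv}. Each of these results assumes a
particular form of degeneration. For arbitrary polynomials on $\R^n$ the order
of magnitude of $N(\lambda)$ is known from the work of Fefferman and Phong
\cite{Fe}, Mohamed and Nourrigat \cite{MN} and Shen \cite{Sh}. The problem of
finding a general formula for the leading term was taken up by Boyarchenko and
Levendorski\u\i\ \cite{BL}. For quasi-homogeneous fields they conjectured that
it is an integral over limits of rescaled coadjoint orbits, and they verified
this in a number of cases. As far as we know, even the existence of a leading
term has remained open for general polynomials, and likewise for general
semialgebraic domains.

Put $B=dA$. Let $v(\ep)$ be the volume of the set of centres of those balls of
radius $\ep$ which lie in $\Omega$ and on which $|V|+|B|\le\ep^{-2}$.
Theorem~\ref{T1} shows that, whenever the spectrum is discrete,
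\[
N(\lambda)\sim c\,\lambda^{n/2}v(\lambda^{-1/2})
\sim C\lambda^\gamma(\log\lambda)^k,\qquad
\gamma\in\mathbb Q,\quad k\in\{0,1,\dots\},
\]
and gives a formula for $c>0$. For $\Omega=\R^n$, Theorem~\ref{T2} adds a
complete expansion of the heat trace, the meromorphic continuation of the zeta
function, and
\[
N(\lambda)=\lambda^\gamma P(\log\lambda)+O(\lambda^{\gamma-\delta})
\]
with $P$ a polynomial and $\delta>0$. No remainder estimate is claimed for
other $\Omega$. Theorem~\ref{T3} gives the same three conclusions for Rockland
operators in irreducible representations. There, two-sided bounds are in
\cite{tER} and the Weyl formula for elliptic elements is in \cite{Ma}.

The viewpoint is suggested by the semiclassical product of Melrose \cite{Me}.
There the diagonals are blown up at $\ep=0$, so that an operator becomes a family of
operators in the rescaled variable, parametrized by the single space. The
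boundary of the single space carries the model operators, and integration is
push-forward under a b-fibration. In the semiclassical product of a closed
manifold the models are translation-invariant. Here the single space must also
be completed where $\ep\to0$ and $|x|\to\infty$ together. The models found
there have their own potentials and walls, and they produce the nonclassical
terms.

Several other ideas are borrowed. Limit sets of rescaled polynomial data go
back to Helffer and Nourrigat \cite{HN}. The use of algebraic integrals to
produce a limiting measure on such a set comes from \cite{BL}. Our formula for
$c$ is of the kind proposed there, but we do not compare the two constructions
term by term. Rescaled heat kernels are integrated in a similar way, for
singular sub-Riemannian structures, in \cite{CHT}. The combination of
resolution and Mellin transform follows Atiyah \cite{At}.

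The space of models is defined in \S\ref{S1}, and the facts needed about
semialgebraic sets are collected in \S\ref{S2}. The local heat trace is shown
in \S\ref{S3} to be continuous and rapidly decreasing on the space of models.
The boundary measure and the Weyl law are obtained in \S\ref{S4}. For
$\Omega=\R^n$ the local trace is shown to be smooth in \S\ref{S5}, the single
space is resolved in \S\ref{S6}, and the complete expansion follows in
\S\ref{S7}. Rockland operators are treated in \S\ref{S8}.

\section{Rescaled operators}\label{S1}

Throughout, $\Omega\subset\R^n$ is non-empty, open and semialgebraic, $A$ is a
real one-form with polynomial coefficients, and $V$ is a real polynomial which
is non-negative on $\Omega$. The operator $H$ is the Friedrichs extension from
$C_c^\infty(\Omega)$, and $N(\lambda)$ counts its eigenvalues in $[0,\lambda]$.
Open balls are written $\bB(x,r)$, with $\bB=\bB(0,1)$, and
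$\jb y=(1+|y|^2)^{1/2}$. We fix a real $\chi\in C_c^\infty(\bB)$ with
$\int\chi^2=1$.

Choose an even integer $d$ bounding the degrees of $V$ and $B$. Let $E$ be the
space of pairs $p=(W,\beta)$, where $W$ is a real polynomial and $\beta$ is a
closed real polynomial two-form, both of degree at most $d$. It is normed by
$\|p\|=\sup_{\bB}(|W|+|\beta|)$. Choose a polynomial one-form $a_\beta$,
depending linearly on $\beta$, with $da_\beta=\beta$.

\begin{definition}
A \emph{model} is a pair $\sigma=(K,p)$ with $K\ne\R^n$ closed and $p\in E$.
Its form $\fq_\sigma$ is the closure of
\[
\int e_\sigma(u)\,dy,\qquad e_\sigma(u)=|(D-a_\beta)u|^2+|W||u|^2,\qquad
u\in C_c^\infty(\R^n\setminus K),
\]
and $H_\sigma$ is the associated operator on $L^2(\R^n\setminus K)$. Functions
of $H_\sigma$ are extended by zero to $L^2(\R^n)$.
\end{definition}

For $x\in\R^n$ and $\ep>0$ set
\[
\sigma_{x,\ep}=\bigl(\ep^{-1}(K-x),\ \ep^2W(x+\ep\,\cdot),\
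\ep^2\beta(x+\ep\,\cdot)\bigr),
\]
where the substitution is made in the coefficients of $\beta$. Consider the map
$u\mapsto\ep^{n/2}u(x+\ep\,\cdot)$, followed by the appropriate polynomial
change of gauge. It is unitary and takes the energy density of $\ep^2\fq_\sigma$
to that of $\fq_{\sigma_{x,\ep}}$. We write
\[
\sigma(x,\ep)=(K(x,\ep),p(x,\ep))=(\R^n\setminus\Omega,V,B)_{x,\ep}.
\]
Thus $\ep^2H$ is unitarily equivalent to $H_{\sigma(x,\ep)}$ for every $x$.

Closed sets are topologized by locally uniform convergence of the functions
$\rho_K=\min(1,\dist(\cdot,K))$, with $\rho_\emptyset=1$. By the
Arzel\`a--Ascoli theorem they form a compact metrizable space. Convergence
$K_j\to K$ means that each point of $K$ is a limit of points $y_j\in K_j$, and
that all accumulation points of such sequences lie in $K$. Let $\cK$ be the
closure of the set of all $K(x,\ep)$.

\begin{definition}
The \emph{space of models} is $\cX=(\cK\setminus\{\R^n\})\times E$. For
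$R\ge1$ put
\[
X_R=\{(K,p)\in\cX;\ \|p\|\le R,\ \rho_K(y)\ge1/R\text{ for some }|y|\le R-1\}.
\]
A function on $\cX$ is \emph{rapidly decreasing} if its supremum over
$\cX\setminus X_R$ is $O(R^{-M})$ in absolute value for every $M$.
\end{definition}

The sets $X_R$ are compact and exhaust $\cX$, and $X_R$ lies in the interior of
$X_{2R}$. The function $v$ of the Introduction is $v(\ep)=\vol\Omega_\ep$,
where
\[
\Omega_\ep=\{x;\ \sigma(x,\ep)\in X_1\}
=\{x;\ \bB(x,\ep)\subset\Omega,\ |V|+|B|\le\ep^{-2}\text{ on }\bB(x,\ep)\}.
\]
These sets increase to $\Omega$ as $\ep\downarrow0$.

\begin{remark}
Translations $\sigma\mapsto\sigma_{y,1}$ act on $\cX$. The quotients
$\cX[j]=(\cX\times(\R^n)^j)/\R^n$ are functorial for all maps of finite sets,
as are the generalized products of \cite{Me}, although they need not be
manifolds. A point $(\ep,x_1,\dots,x_j)$ determines the point of $\cX[j]$ with
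coordinates $\sigma(x_1,\ep)$ and $(x_i-x_1)/\ep$. The latter are the
projective coordinates at the front face in \cite[\S9]{Me}. The decay of the
heat kernel makes it unnecessary to compactify in these variables, so we work
on the single space $\cX[1]=\cX$.
\end{remark}

\begin{lemma}\label{L1}
There is $c>0$ such that, for $R\ge1$ and $\eta=cR^{-d-1}$, the set
$\{x;\ \sigma(x,\ep)\in X_R\}$ lies within distance $R\ep$ of
$\Omega_{\eta\ep}$ and has volume at most $(R/\eta)^nv(\eta\ep)$.
\end{lemma}

\begin{proof}
Suppose $\sigma(x,\ep)=(K,W,\beta)\in X_R$. Some ball
$\bB(y,1/R)\subset\bB(0,R)$ misses $K$, and $|W|+|\beta|\le CR^{d+1}$ on it.
Choose $c$ so that $2\eta\le1/R$ and $CR^{d+1}\le\eta^{-2}$. Then
$\bB(x+\ep y,\eta\ep)\subset\Omega_{\eta\ep}$. So $\Omega_{\eta\ep}$ fills at
least the fraction $(\eta/R)^n$ of $\bB(x,R\ep)$. The integral of this fraction
over all $x$ is $v(\eta\ep)$.
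\end{proof}

\begin{lemma}\label{L2}
If $H$ has compact resolvent then every $\Omega_\ep$ is bounded.
\end{lemma}

\begin{proof}
We have $\fq_\sigma(\chi)\le C$ for $\sigma\in X_1$. So for each
$x\in\Omega_\ep$ there is a normalized test function for $H$, supported in
$\bB(x,\ep)$, with energy at most $C\ep^{-2}$. If $\Omega_\ep$ is unbounded,
infinitely many of these have disjoint supports.
\end{proof}

\section{Semialgebraic families}\label{S2}

A semialgebraic family is the collection of fibres of a semialgebraic set under
a coordinate projection. Besides the Tarski--Seidenberg theorem and
stratification, we use two results.

\begin{enumerate}
\item[(V)] Let $S_\ep$, $\ep>0$, be a semialgebraic family of sets of finite
volume. By Comte, Lion and Rolin \cite{CLR}, $\vol S_\ep$ is a polynomial in
globally subanalytic functions of $\ep$ and their logarithms. Hence, by
Puiseux's theorem, it either vanishes for small $\ep$ or is asymptotic to
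$c\,\ep^a|\log\ep|^k$ with $c>0$, $a\in\mathbb Q$ and $k\in\{0,1,\dots\}$.
\item[(H)] The Hausdorff limit of a convergent sequence of compact sets from a
bounded semialgebraic family is semialgebraic; see \cite{LS}.
\end{enumerate}

Applying (H) to the sets $K(x,\ep)\cup\{\infty\}$ in the $n$-sphere shows that
every element of $\cK$ is semialgebraic.

\begin{lemma}\label{L3}
Let $S_j\subset\R^m$ belong to one semialgebraic family. After passing to a
subsequence there is a polynomial $P\ne0$, of degree bounded in terms of the
family, with the following property. If $P(y)\ne0$ and $y$ is a limit of points
$y_j\in S_j$, then a fixed neighbourhood of $y$ lies in $S_j$ for all large
$j$.
\end{lemma}

\begin{proof}
The boundary of $S_j$ lies in the zero set of the product $P_j$ of the non-zero
polynomials defining it. Normalize $P_j$ and pass to a limit $P\ne0$. For large
$j$ a small ball about $y$ meets $S_j$ and contains no zero of $P_j$, so it
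lies in $S_j$.
\end{proof}

\begin{lemma}\label{L4}
There is $c>0$ such that, for every $K\in\cK$, every ball of radius $\eta$
contains a ball of radius $c\eta$ which lies either in $K$ or in its
complement.
\end{lemma}

\begin{proof}
Since $\cK$ is invariant under rescaling we may take the ball to be $\bB$. By
Lemma~\ref{L3}, $\partial K$ lies in the zero set of a polynomial $P\ne0$ of
bounded degree. Normalize so that the maximum of $|P|$ on $|y|\le\frac12$ is
$1$. Then $|\nabla P|\le C$ on $\bB$. So $P$ has no zero in a ball of fixed
radius about a point where the maximum is attained.
\end{proof}

Dirichlet conditions can be lost in the limit of a general sequence of closed
sets. This does not happen here.

\begin{proposition}\label{P1}
Suppose $K_j=K(x_j,\ep_j)\to K$, and that $u_j\in H^1_0(\R^n\setminus K_j)$
converges weakly to $u$ in $H^1(\R^n)$. Then $u\in H^1_0(\R^n\setminus K)$.
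\end{proposition}

\begin{proof}
We pass to subsequences freely. By Lemma~\ref{L3}, $u=0$ almost everywhere on
$K$. Since $K$ is semialgebraic, $\partial K$ is a smooth hypersurface outside
a closed semialgebraic set $\Sigma$ of dimension at most $n-2$. We claim that
the trace of $u$ on $\partial K\setminus\Sigma$ vanishes.

Near a point of this hypersurface, each side lies either in $K$ or in its
complement. If one side lies in $K$ the claim is clear. Otherwise choose
orthonormal coordinates $(y',y_n)$ and a closed cylinder $U\times I$ about the
point, in which $K$ is the graph of a smooth function $h$ from $U$ to the
interior of $I$. Then $|y_n-h(y')|\le\delta_j$ on $K_j\cap(U\times I)$, where
$\delta_j\to0$. Let $U_j\subset U$ be the projection of $K_j\cap(U\times I)$.
Integration along vertical segments gives
\begin{equation}\label{trace}
\int_{U_j}|u_j(y',h(y'))|^2\,dy'\le\delta_j\|\partial_nu_j\|^2,
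\end{equation}
first for elements of $C_c^\infty(\R^n\setminus K_j)$ and then by density.

The $U_j$ belong to one semialgebraic family, and every interior point of $U$
is a limit of points of $U_j$. By Lemma~\ref{L3}, almost every point of $U$
lies in $U_j$ for all large $j$. The traces of $u_j$ converge in $L^2(U)$, by
compactness of the trace map. So \eqref{trace} proves the claim.

It follows that $\phi u\in H^1_0(\R^n\setminus K)$ for every
$\phi\in C_c^\infty(\R^n\setminus\Sigma)$. A function in $H^1(\R^n)$ belongs to
$H^1_0(\R^n\setminus K)$ exactly when its quasi-continuous representative
vanishes on $K$ outside a set of capacity zero \cite[Theorem 9.1.3]{AH}. The
set $\Sigma$ has capacity zero, being a finite union of submanifolds of
codimension at least two. This gives the result.
\end{proof}

\section{Local traces}\label{S3}

The diamagnetic inequality and domain monotonicity give
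$|e^{-sH_\sigma}f|\le e^{s\Delta}|f|$ for $s>0$; see for instance \cite{HS}.
Hence, for $\phi\in C_c^\infty(\R^n)$,
\begin{equation}\label{hs}
\|\phi H_\sigma^je^{-sH_\sigma/2}\|_{\HS}
\le\|\phi e^{-sH_\sigma/4}\|_{\HS}\,\|H_\sigma^je^{-sH_\sigma/4}\|
\le C(\phi,j,s)
\end{equation}
uniformly in $\sigma$. We also use the localization identity, for real $\phi$
and $u$ in the domain of $H_\sigma$,
\begin{equation}\label{ims}
\fq_\sigma(\phi u)=\re\jb{\phi H_\sigma u,\phi u}+\||\nabla\phi|u\|^2.
\end{equation}

\begin{definition}
The \emph{local trace} is $F(z,\sigma)=\tr(\chi e^{-zH_\sigma}\chi)$, for
$\re z>0$.
\end{definition}

\begin{lemma}\label{L5}
For $z>0$, with both sides possibly infinite,
\begin{equation}\label{push}
\tr e^{-z\ep^2H}=\ep^{-n}\int_{\R^n}F(z,\sigma(x,\ep))\,dx.
\end{equation}
If $e^{-tH}$ is of trace class for all $t>0$, this holds for $\re z>0$.
\end{lemma}

\begin{proof}
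The integrand equals $\tr(\chi_xe^{-z\ep^2H}\chi_x)$, where
$\chi_x=\chi((\cdot-x)/\ep)$ satisfies $\int\chi_x^2\,dx=\ep^n$. For real $z$
apply Tonelli's theorem to the squared modulus of the kernel of
$e^{-z\ep^2H/2}$. In the second case expand in eigenfunctions.
\end{proof}

The next lemma is a crude form of the uncertainty principle of
\cite{Fe,HN,Sh}.

\begin{lemma}\label{L6}
Let $\theta=2/(d+2)$. For large $R$, for $\sigma\in\cX\setminus X_R$ and for $u$
in the form domain,
\[
\|u\|^2_{L^2(\bB)}\le CR^{-\theta}\fq_\sigma(u).
\]
\end{lemma}

\begin{proof}
By Besicovitch's covering theorem it suffices to find, for each $y\in\bB$, a
radius $\eta\le CR^{-\theta/2}$ with
\begin{equation}\label{poinc}
\int_{\bB(y,\eta)}|u|^2\le C\eta^2\int_{\bB(y,\eta)}e_\sigma(u).
\end{equation}

Suppose first that $\|p\|>R$. The norm of the rescaled pair $p_{y,\eta}$ tends
to zero with $\eta$, and it is at least $c\eta^{d+2}\|p\|$ for $\eta\le1$. So
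it equals $1$ for some $\eta\le CR^{-\theta/2}$. Now consider the lowest
eigenvalue of the form $\int_{\bB}e_{(\emptyset,p')}$ on $H^1(\bB)$. It is
continuous in $p'\in E$. It is positive for $p'\ne0$, since a null vector is
parallel and so nowhere zero, which forces both components of $p'$ to vanish.
It is therefore bounded below on $\|p'\|=1$, and rescaling gives \eqref{poinc}.

If $\|p\|\le R$ and $R\ge3$, then every ball of radius $1/R$ centred in
$\bB(0,2)$ meets $K$. Take $\eta=1/(cR)\le1$, with $c$ from Lemma~\ref{L4}.
Then $u$ vanishes on a ball of radius $c\eta$ in $\bB(y,\eta)$. Poincar\'e's
inequality for $|u|$ and the bound $|\nabla|u||\le|(D-a_\beta)u|$ give
\eqref{poinc}.
\end{proof}

\begin{proposition}\label{P2}
For each $s>0$ the function $F(s,\cdot)$ is non-negative, continuous and
rapidly decreasing on $\cX$. It is positive on $X_1$.
\end{proposition}

\begin{proof}
We have $F(s,\sigma)=\|e^{-sH_\sigma/2}\chi\|_{\HS}^2$. This is positive on
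$X_1$, since the semigroup is injective on
$L^2(\R^n\setminus K)\supset L^2(\bB)$.

For the decay we show, by induction on $m$, that
\[
\|\phi H_\sigma^je^{-sH_\sigma/2}\|_{\HS}^2=O(R^{-m\theta})
\quad\text{on }\cX\setminus X_R
\]
for all $j$ and all real $\phi\in C_c^\infty(\bB)$. The case $m=0$ is
\eqref{hs}. Let $u$ run through the images of an orthonormal basis under
$H_\sigma^je^{-sH_\sigma/2}$. Apply Lemma~\ref{L6} to $\phi u$, use \eqref{ims}
and sum. The resulting terms are covered by the inductive hypothesis, so a
factor $R^{-\theta}$ is gained.

For continuity it suffices to consider sequences
$\sigma_j=(K_j,p_j)\to\sigma\in\cX$ with $K_j=K(x_j,\ep_j)$, since such points
are dense in the metrizable space $\cX$. Fix $f\in L^2$ and put
$u_j=(H_{\sigma_j}+1)^{-1}f$. This sequence is bounded in $L^2$ and in
$H^1_{\mathrm{loc}}$. Let $u$ be the weak limit of a subsequence. The
coefficients converge locally uniformly, so
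\[
\int e_\sigma(u)\le\liminf\fq_{\sigma_j}(u_j)<\infty.
\]
By Proposition~\ref{P1}, $\phi u$ lies in $H^1_0(\R^n\setminus K)$, and hence
in the domain of $\fq_\sigma$, for every $\phi\in C_c^\infty(\R^n)$. If
$\phi=1$ near $0$ then $\phi(\cdot/L)u\to u$ in the form norm as $L\to\infty$,
so $u$ is in the form domain.

Each element of $C_c^\infty(\R^n\setminus K)$ is a test function for
$\sigma_j$ when $j$ is large. Passing to the limit in the weak equation gives
$u=(H_\sigma+1)^{-1}f$. Moreover
\[
\fq_{\sigma_j}(u_j)+\|u_j\|^2=\jb{f,u_j}\longrightarrow\fq_\sigma(u)+\|u\|^2.
\]
Both terms are lower semicontinuous, so $\|u_j\|\to\|u\|$. Thus the resolvents
converge strongly. So do the semigroups, which are continuous functions of the
resolvents vanishing at $0$.

Finally let $\psi_\kappa=2^{-n/2}\chi e^{i\pi\kappa\cdot y}$ for
$\kappa\in\mathbb Z^n$. Parseval's formula on $[-1,1]^n$ gives
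\begin{equation}\label{fourier}
F(z,\sigma)=\sum_\kappa G_\kappa(z,\sigma),\qquad
G_\kappa(z,\sigma)=\jb{e^{-zH_\sigma}\psi_\kappa,\psi_\kappa},
\end{equation}
and also
\[
\sum_\kappa\pi^2|\kappa|^2G_\kappa(s,\sigma)
=\|\nabla\circ\chi e^{-sH_\sigma/2}\|_{\HS}^2.
\]
By \eqref{hs} and \eqref{ims} the last expression is bounded when $p$ is
bounded. So the series for $F(s,\sigma_j)$ has uniformly small tails, and each
of its terms converges.
\end{proof}

\section{The boundary measure}\label{S4}

Suppose that all the $\Omega_\ep$ are bounded. The function $v$ is
non-increasing, and positive for small $\ep$. By (V),
\begin{equation}\label{v}
v(\ep)\sim c_0\,\ep^{n-2\gamma}|\log\ep|^k,\qquad
c_0>0,\quad\gamma\in\mathbb Q,\quad\gamma\ge n/2.
\end{equation}
This defines $\gamma$ and $k$. Let $\mu_\ep$ be the image of the measure
$dx/v(\ep)$ under $x\mapsto\sigma(x,\ep)$.

\begin{proposition}\label{P3}
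There is a translation-invariant Radon measure $\mu$ on $\cX$, with
$\mu(X_1)\ge1$, such that every continuous rapidly decreasing $f$ is integrable
and
\[
\lim_{\ep\downarrow0}\int f\,d\mu_\ep=\int f\,d\mu.
\]
\end{proposition}

\begin{proof}
By \eqref{v}, $v(\eta\ep)\le C\eta^{n-2\gamma-1}v(\ep)$ for $\eta\le1$ and
$\ep\le\ep_0$. So Lemma~\ref{L1} gives a fixed $M$ with
\begin{equation}\label{growth}
\mu_\ep(X_R)\le CR^M,\qquad R\ge1,\quad\ep\le\ep_0.
\end{equation}

Let $g$ be a real polynomial in the coordinates of $p$ and in finitely many of
the values $\rho_K(y)$. By the Tarski--Seidenberg theorem,
$(g1_{X_R})(\sigma(x,\ep))$ is a bounded semialgebraic function of $(x,\ep)$.
Apply (V) to the regions under the graphs of its positive and negative parts.
This shows that each $\int_{X_R}g_\pm\,d\mu_\ep$ either vanishes for small
$\ep$ or is asymptotic to a multiple of $\ep^b|\log\ep|^l$, for some $b$ and
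$l$. It is bounded by \eqref{growth}, so it converges.

By the Stone--Weierstrass theorem such $g$ are dense in $C(X_R)$. Hence
$\int f\,d\mu_\ep$ converges for every $f\in C_c(\cX)$, and the limit defines
$\mu$. Each $\mu_\ep$ is translation-invariant and gives mass $1$ to the
compact set $X_1$. So $\mu$ is invariant and $\mu(X_1)\ge1$. It also satisfies
\eqref{growth}, with another constant.

If $f$ is rapidly decreasing, a dyadic sum using \eqref{growth} shows that the
integral of $|f|$ over $\cX\setminus X_R$ is $O(1/R)$. This holds for $\mu$ and
uniformly for the $\mu_\ep$, so the convergence extends to $f$.
\end{proof}

\begin{theorem}\label{T1}
The operator $H$ has compact resolvent if and only if every $\Omega_\ep$ is
bounded. In that case, with $c_0$, $\gamma$ and $k$ as in \eqref{v},
\begin{equation}\label{weyl}
N(\lambda)\sim c\,\lambda^{n/2}v(\lambda^{-1/2})
\sim2^{-k}c\,c_0\,\lambda^\gamma(\log\lambda)^k
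\quad\text{as }\lambda\to\infty,
\end{equation}
where
\begin{equation}\label{const}
c=\int_{\cX}\tr\bigl(\chi\,1_{[0,1]}(H_\sigma)\,\chi\bigr)\,d\mu(\sigma)
\in(0,\infty).
\end{equation}
\end{theorem}

\begin{proof}
Necessity is Lemma~\ref{L2}. Suppose the $\Omega_\ep$ are bounded. By
Lemma~\ref{L5} and Propositions~\ref{P2} and~\ref{P3}, for each $s>0$,
\begin{equation}\label{heat}
\frac{\ep^n}{v(\ep)}\tr e^{-s\ep^2H}=\int F(s,\cdot)\,d\mu_\ep
\longrightarrow\Lambda(s)=\int F(s,\cdot)\,d\mu\in(0,\infty).
\end{equation}
In particular $e^{-tH}$ is of trace class for all $t>0$, so the resolvent is
compact. Taking $s=1$ gives $\tr e^{-tH}\sim\Lambda(1)t^{-n/2}v(t^{1/2})$.
Karamata's Tauberian theorem now yields \eqref{weyl} with
$c=\Lambda(1)/\Gamma(\gamma+1)$.

From \eqref{v} and \eqref{heat} it also follows that
$\Lambda(s)=\Lambda(1)s^{-\gamma}$. But $\Lambda$ is the Laplace transform of
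the measure
\[
I\longmapsto\int\tr\bigl(\chi1_I(H_\sigma)\chi\bigr)\,d\mu(\sigma)
\]
on $[0,\infty)$. By uniqueness of the Laplace transform, this measure gives
mass $\Lambda(1)/\Gamma(\gamma+1)$ to $[0,1]$. This proves \eqref{const}.
\end{proof}

\begin{exam}
The formula can be checked against two results of Simon \cite{Si2} in the
plane.

For the Laplacian on $\{|x_1x_2|<1\}$ we have $v(\ep)\sim8|\log\ep|$, and $\mu$
is the unit mass at the free Laplacian. So $c=1/(4\pi)$ and
$N(\lambda)\sim\pi^{-1}\lambda\log\lambda$.

For $V=x_1^2x_2^2$ on $\R^2$ we have $v(\ep)\sim12\ep^{-1}|\log\ep|$. The main
contribution comes from $|x|\ll\ep^{-2}$, where the rescaled potential is close
to the constant $w^2$ with $w=\ep|x_1x_2|$. The measure $\mu$ is $dw$ on
$w\ge0$. So $c=(4\pi)^{-1}\int_0^1(1-w^2)\,dw=1/(6\pi)$ and
$N(\lambda)\sim\pi^{-1}\lambda^{3/2}\log\lambda$.
\end{exam}

\section{Smoothness of the local trace}\label{S5}

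From now on $\Omega=\R^n$, so $K=\emptyset$ and $\cX=E$. The map $p(x,\ep)$ is
polynomial, and it takes values in the closed convex cone
\[
\cC=\{(W,\beta)\in E;\ W\ge0\}.
\]
This cone has non-empty interior, because $d$ is even. For any closed convex
cone $\cC$ with non-empty interior, let $\cS(\cC)$ be the space of restrictions
to $\cC$ of smooth functions for which all the seminorms
$\sup_{\cC}\jb p^M|\partial^\alpha G|$ are finite.

\begin{proposition}\label{P4}
For $\re z=1$ we have $F(z,\cdot)\in\cS(\cC)$, and each of its seminorms is
bounded by a constant times a power of $|z|$.
\end{proposition}

\begin{proof}
Put $U(s,p)=e^{-szH_p}$ for $0\le s\le1$ and $p\in\cC$. Call a family of
operators on $\cS(\R^n)$ \emph{tempered} if each seminorm of the image is
bounded by a continuous seminorm of the argument, times a power of
$|z|\jb p$. We first show that $U$ is tempered.

Let $\phi\in\cS(\R^n)$ and $u=U(s,p)\phi$. Put $\Pi=D-a_\beta$ and
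$w=\min(L,\jb{y/|z|}^M)$. Then $|z||\nabla w|\le Mw$, so
\[
\frac d{ds}\|wu\|^2=-2\re\bigl(z\jb{H_pu,w^2u}\bigr)
\le-2\|w\Pi u\|^2+4M\|w\Pi u\|\|wu\|\le2M^2\|wu\|^2.
\]
Integrate, let $L\to\infty$ and replace $\phi$ by $H_p^j\phi$. This gives
\[
\|\jb y^MH_p^ju\|\le e^{M^2}|z|^M\|\jb y^MH_p^j\phi\|.
\]
The interior elliptic estimate, applied on balls whose radius is a large
negative power of $2\jb p\jb y$, gives
\begin{equation}\label{ell}
\|u\|_{H^{2m}(\bB(y,1))}\le C(\jb p\jb y)^{C}
\sum_{j\le m}\|H_p^ju\|_{L^2(\bB(y,2))},
\end{equation}
with $C$ depending only on $m$, $n$ and $d$. Together these show that $U$ is
tempered.

On $\cS(\R^n)$ we therefore have Duhamel's formula
\[
U(s,p')-U(s,p)=-z\int_0^sU(s-s',p')(H_{p'}-H_p)U(s',p)\,ds'.
\]
For $p\in\cC$, $H_p$ is a differential operator with coefficients polynomial in
$(y,p)$. So $U$ is locally Lipschitz on $\cC$ and differentiable in the
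interior, with
\[
\partial_pU(s,p)=-z\int_0^sU(s-s',p)(\partial_pH_p)U(s',p)\,ds'.
\]
By induction it is smooth in the interior, and all its derivatives are
tempered. Consequently each derivative in $p$ of the function $G_\kappa(z,p)$
in \eqref{fourier} is polynomially bounded in $z$, $p$ and $\kappa$.

The function $G_\kappa$ itself satisfies
$|G_\kappa(z,p)|\le\|e^{-H_p/2}\psi_\kappa\|^2\le F(1,p)$, so it is rapidly
decreasing in $p$ by Proposition~\ref{P2}. By \eqref{ell} the norm of
$\chi e^{-H_p/2}$ from $L^2$ to $H^{2m}$ is polynomially bounded in $p$. By
duality $|G_\kappa|\le C\jb p^{C}\jb\kappa^{-4m}$. Taking geometric means shows
that $G_\kappa$ is rapidly decreasing in $(p,\kappa)$, uniformly in $z$.

Now choose a basis of $E$ contained in $\cC$. For a basis vector $e$ and a
function $g$ smooth in the interior of $\cC$, Taylor's formula gives
\[
|\partial_eg(p)|\le\frac2h\sup|g|+h\sup|\partial_e^2g|,\qquad0<h\le1,
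\]
with suprema over the segment from $p$ to $p+e$. Take $h$ to be a large
negative power of $\jb p\jb\kappa$. By induction on the order, every derivative
of $G_\kappa$ is rapidly decreasing in $(p,\kappa)$, with constants polynomial
in $|z|$. Summing over $\kappa$ gives the stated bounds in the interior of
$\cC$. Since $\cC$ is convex, Whitney's theorem \cite{Wh} provides a smooth
extension across its boundary.
\end{proof}

\section{Resolution and push-forward}\label{S6}

We now resolve the single space. The integrand in \eqref{push} becomes smooth
on a manifold with corners, on which $\ep$ is a b-fibration near $\ep=0$. The
expansion is then an instance of the push-forward theorem of \cite{Me2}. We
give the argument, since the dependence on the integrand is needed.

\begin{proposition}\label{P5}
Let $\cC$ be a closed convex cone with non-empty interior in a
finite-dimensional space. Let $p(x,\ep)$ be a polynomial map on
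$\R^n\times\R$ with values in $\cC$ for $\ep>0$. Suppose that
$|p(x,\ep)|\to\infty$ as $|x|\to\infty$, locally uniformly in $\ep>0$. Then
there are $\ep_0>0$ and integers $q>0$ and $j_0$ such that, for all
$G\in\cS(\cC)$, all integers $J$ and $0<\ep<\ep_0$,
\begin{equation}\label{exp}
\int G(p(x,\ep))\,dx=\sum_{j=j_0}^J\sum_{l=0}^nc_{j,l}(G)\,
\ep^{j/q}(\log\ep)^l+O\bigl(\ep^{(J+\frac12)/q}\bigr).
\end{equation}
Each coefficient, and the constant in each remainder, is bounded by a
continuous seminorm of $G$.
\end{proposition}

\begin{proof}
By semialgebraicity, $|p|$ grows at least like a positive power of $|x|$,
locally uniformly in $\ep>0$. So the integral $I(\ep)$ is continuous for
$\ep>0$.

Substitute $x_i=\tan\theta_i$ with $|\theta_i|<\pi/2$. The coordinates of $p$
become $p_\nu=f_\nu/g$, where $g$ is a positive power of $\prod\cos\theta_i$
and the $f_\nu$ are analytic in $(\theta,\ep)\in\R^{n+1}$. Let $\Phi$ be the
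product of $\ep$, $g$, the $f_\nu$ and the $f_\nu-g$, omitting factors which
vanish identically.

We use Hironaka's theorem in the form stated in \cite{At}. Over a
neighbourhood of any point there is a proper analytic map from a manifold,
which is an isomorphism over $\Phi\ne0$, such that the lift of $\Phi$ is a
monomial times a unit in suitable coordinates $y$ centred at any given point.
Each factor of $\Phi$ then has the same form. When this holds for $f_\nu$, $g$
and $f_\nu-g$, one of $f_\nu$ and $g$ divides the other \cite[Lemma 4.7]{BM}.
So each non-zero $p_\nu$ is a unit times a monomial, or a unit divided by a
monomial.

By properness, finitely many charts centred over $\ep=0$ cover the lift of the
region of integration for small $\ep$. Up to a null set, this lift meets each
chart in a union of open orthants. On each of them the Jacobian has constant
sign. We may take the orthant to be $\{y_j>0,\ 1\le j\le n+1\}$ and absorb a
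unit into one coordinate, so that $\ep=y^a$ with $a\ne0$.

Call the index $j$ \emph{polar} if some $p_\nu$ has a pole along $y_j=0$. For
such $j$ we have $|p|\ge c/y_j$. The derivatives of $p$ are bounded by negative
powers of the polar coordinates. So $G\circ p$ is smooth on the closed orthant
and vanishes to infinite order on the polar faces, with all bounds controlled
by seminorms of $G$.

Let $\psi(\ep)$ be a cutoff with small support, equal to $1$ near $0$. By a
partition of unity, the Mellin transform
$\int\psi(\ep)I(\ep)\ep^s\,d\ep/\ep$ is a finite sum of integrals
\begin{equation}\label{mellin}
\int_{(0,\infty)^{n+1}}y^{sa+b}\,h(y)\,
\frac{dy_1\cdots dy_{n+1}}{y_1\cdots y_{n+1}},\qquad b\in\mathbb Z^{n+1}.
\end{equation}
Here $h$ is $G\circ p$ times a fixed smooth function of compact support, which
includes the Jacobian of the resolution.

Consider an index with $a_j=0$. If no $\cos\theta_i$ vanishes on $y_j=0$, then
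$b_j=1$. Otherwise, on approaching an interior point of that face,
$|x|\to\infty$ while $\ep$ has a positive limit. The hypothesis then shows that
$j$ is polar, so a power of $y_j$ can be absorbed into $h$ to make $b_j=1$.
Thus \eqref{mellin} converges absolutely for large $\re s$.

Integrate by parts $L$ times in each variable with $a_j>0$. This writes
\eqref{mellin} as the product of
\[
\prod_{a_j>0}\ \prod_{l=0}^{L-1}(a_js+b_j+l)^{-1}
\]
and an integral which is holomorphic in a half-plane. These half-planes exhaust
$\mathbb C$ as $L\to\infty$. On closed vertical strips in them, the integral is
bounded by a seminorm of $G$.

So the Mellin transform is meromorphic, with poles of order at most $n+1$ in
$q^{-1}\mathbb Z$, where $q$ is a common multiple of the non-zero $a_j$. It
decreases rapidly in vertical strips. Mellin inversion, with the contour moved
to $\re s=-(J+\frac12)/q$, gives \eqref{exp}.
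\end{proof}

\section{The complete expansion}\label{S7}

The polynomial bounds in $z$ give a power saving for the counting function.

\begin{lemma}\label{L7}
Let $T\ge0$ be self-adjoint, with $e^{-tT}$ of trace class for $t>0$. Suppose
that, for $\re z=1$, $\tr e^{-ztT}$ has an expansion in $t$ of the form
\eqref{exp}, with coefficients and remainder constants polynomially bounded in
$z$. Suppose that for $z=1$ its leading part is $t^{-\gamma}P_0(-\log t)$, with
$\gamma>0$ and $P_0\ne0$ of degree $k$. Then the counting function of $T$
satisfies
\[
N_T(\lambda)=\lambda^\gamma P(\log\lambda)+O(\lambda^{\gamma-\delta})
\]
for a polynomial $P$ of degree $k$ and some $\delta>0$.
\end{lemma}

\begin{proof}
There is a unique polynomial $P$, of degree $k$, such that
$N_0(\lambda)=\lambda^\gamma P(\log\lambda)$ satisfies
\[
\int_0^\infty e^{-w\lambda}\,dN_0(\lambda)=w^{-\gamma}P_0(-\log w),
\qquad\re w>0.
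\]
Indeed the map $P\mapsto P_0$ is triangular, with diagonal entries
$\Gamma(\gamma+1)$. Put
\[
r_t(z)=t^\gamma\int e^{-zt\lambda}\,d(N_T-N_0)(\lambda),
\qquad\delta_0=1/(2q).
\]
The function $r_t$ is holomorphic in $\re z>0$. It is $O(|\log t|^k)$ locally
uniformly there, since $|\tr e^{-ztT}|\le\tr e^{-(\re z)tT}$. On the segment
$[1,2]$ it is $O(t^{\delta_0})$. By the two-constants theorem, $r_t(z)\to0$ as
$t\downarrow0$ for each $z$.

For $\re z=1$, the terms of non-positive order in the expansion of $r_t(z)$
must therefore vanish. Hence $|r_t(z)|\le C|z|^mt^{\delta_0}$ on that line, for
some integer $m$.

A smooth function $f$ supported in $[-2,2]$ can be written
\[
f(\nu)=\int g(\tau)e^{-(1+i\tau)\nu}\,d\tau,\qquad
|g(\tau)|\le C\jb\tau^{-m-2}\|f\|_{C^{m+2}}.
\]
Taking $t=1/\lambda$ gives
\[
\int f(\nu/\lambda)\,d(N_T-N_0)(\nu)
=O\bigl(\|f\|_{C^{m+2}}\lambda^{\gamma-\delta_0}\bigr).
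\]
On $[0,\infty)$, bound $1_{[0,1]}$ above and below by such functions, with
values in $[0,1]$, which differ from it only within distance $\eta$ of $1$.
Then
\[
|N_T(\lambda)-N_0(\lambda)|\le C\eta\lambda^\gamma(\log\lambda)^k
+C\eta^{-m-2}\lambda^{\gamma-\delta_0}.
\]
The choice $\eta=\lambda^{-\delta_0/(m+3)}$ gives the result for any
$\delta<\delta_0/(m+3)$.
\end{proof}

\begin{theorem}\label{T2}
Let $A$ and $V\ge0$ be polynomial on $\R^n$, and suppose that $H$ has compact
resolvent. Let $\gamma$ and $k$ be as in \eqref{v}. Then there are an integer
$q>0$ and polynomials $P_j$ of degree at most $n$, with $P_0$ of degree $k$,
such that
\begin{equation}\label{full}
\tr e^{-tH}\sim\sum_{j\ge0}t^{-\gamma+j/q}P_j(-\log t)
\quad\text{as }t\downarrow0.
\end{equation}
The zeta function $\tr H^{-s}$ extends meromorphically to $\mathbb C$, with
poles only at rational points. There are a polynomial $P$ of degree $k$ and
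$\delta>0$ such that
\begin{equation}\label{power}
N(\lambda)=\lambda^\gamma P(\log\lambda)+O(\lambda^{\gamma-\delta}).
\end{equation}
\end{theorem}

\begin{proof}
If $\|p(x,\ep)\|\le R$ with $R\ge1$, then $x\in\Omega_{\ep/\sqrt R}$. So
Lemma~\ref{L2} gives the hypothesis of Proposition~\ref{P5}. Apply that
proposition to \eqref{push}, with $G=F(z,\cdot)$ and $t=\ep^2$. By
Proposition~\ref{P4} this gives an expansion of $\tr e^{-ztH}$ on $\re z=1$,
with constants polynomially bounded in $z$.

For $z=1$ the leading term is identified by \eqref{v} and \eqref{heat}. This
proves \eqref{full}, and Lemma~\ref{L7} gives \eqref{power}. Finally $H>0$,
since a null vector would have constant modulus. The continuation of the zeta
function follows by taking the Mellin transform of \eqref{full}.
\end{proof}

\begin{exam}
Let $\fg$ be a compact semisimple Lie algebra of dimension $m$ and rank $r$,
with an invariant inner product. Consider the Yang--Mills Hamiltonian
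\[
H=-\Delta+|[X,Y]|^2\quad\text{on }L^2(\fg\times\fg),
\]
of the type shown to have discrete spectrum in \cite{Si1}. The supremum of
$|[\cdot,\cdot]|$ on the ball of radius $\ep$ about $(X,Y)$ is comparable to
$|[X,Y]|+\ep(|X|+|Y|)+\ep^2$. So, for small $\ep$, $\Omega_\ep$ lies between
two sets of the form
\[
\{|X|,|Y|\le c\ep^{-2},\ |[X,Y]|\le c\ep^{-1}\}.
\]
By Weyl's integration formula, the volume of
$\{|X|,|Y|\le1,\ |[X,Y]|\le\eta\}$ is comparable to
\[
\int_{X\in\mathfrak t,\ |X|\le1}\ \prod_{\alpha>0}\min(|\alpha(X)|,\eta)^2\,dX,
\]
where $\mathfrak t$ is a Cartan subalgebra and $\alpha$ runs over the positive
roots. This is comparable to $\eta^{m-r}$. Rescaling, with $\eta$ a multiple of
$\ep^3$, shows that $v(\ep)$ is comparable to $\ep^{-m-3r}$. Since $n=2m$,
Theorem~\ref{T2} gives
\[
N(\lambda)=C\lambda^{3(m+r)/2}\bigl(1+O(\lambda^{-\delta})\bigr),\qquad C>0.
\]
\end{exam}

\section{Rockland operators}\label{S8}

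Let $\mathsf G$ be a simply connected graded nilpotent Lie group, with
dilations $\delta_\ep$ of positive integer weights. A positive Rockland
operator $\mathcal R$ is a positive left-invariant differential operator,
homogeneous of some degree $\nu>0$, which is injective on the smooth vectors of
each non-trivial irreducible unitary representation. Here Kirillov's character
formula takes the place of Lemma~\ref{L5}, and Hulanicki's theorem takes the
place of Proposition~\ref{P4}.

\begin{theorem}\label{T3}
Let $\pi$ be an infinite-dimensional irreducible unitary representation of
$\mathsf G$, with coadjoint orbit $\mathcal O$ of dimension $n$. Then the
conclusions of Theorem~\ref{T2} hold for $H=\pi(\mathcal R)$, for some rational
$\gamma>0$ and some integer $0\le k\le n$.
\end{theorem}

\begin{proof}
By Hulanicki's theorem, the convolution kernel of $f(\mathcal R)$ lies in
$\cS(\mathsf G)$ and depends continuously on $f\in\cS(\R)$; see \cite{Hu} and
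\cite[Chapter 4]{FR}. So the kernel $h_z$ of $e^{-z\mathcal R}$ is a Schwartz
function, with seminorms polynomially bounded on $\re z=1$. Its image under
$\pi$ is $e^{-zH}$. This is standard for real $z$ \cite{tER} and follows for
complex $z$ by holomorphy.

Let $G_z\in\cS(\fg^*)$ be the Fourier transform of $h_z\circ\exp$, where $\fg$
is now the Lie algebra of $\mathsf G$. Homogeneity and the character formula
\cite[Chapter 4]{CG} give
\[
\tr e^{-z\ep^\nu H}=\int_{\mathcal O}G_z(\delta_\ep^*\xi)\,d\xi,
\]
where $d\xi$ is the suitably normalized invariant measure. The orbit is the
graph $x\mapsto\xi(x)$ of a polynomial map over an $n$-dimensional subspace,
and $d\xi$ is a constant multiple of $dx$ \cite[Chapter 3]{CG}. So
Proposition~\ref{P5} applies with $\cC=\fg^*$ and
$p(x,\ep)=\delta_\ep^*\xi(x)$. This gives the expansion, with constants
polynomially bounded in $z$.

In Kirillov's model, $H$ is a differential operator with polynomial
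coefficients on $\R^{n/2}$. Testing on Hermite functions shows that its
eigenvalues grow at most polynomially, so $\gamma>0$. Lemma~\ref{L7} now gives
\eqref{power}. A null vector of $H$ is fixed by $\pi(h_1)$, so it is smooth and
vanishes by the Rockland condition. The zeta function is then continued as
before.
\end{proof}

\end{document}
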